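\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\pt{\partial}
\def\eps{\epsilon}
\DeclareMathOperator\GG{G}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\begin{document}
\title[An h-principle for closed $\GG_2$ structures]{An h-principle for closed $\GG_2$ structures on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an existence h-principle for closed $\GG_2$ structures on a large class of compact $7$-manifolds. Suppose that $M$ is simply connected and spin, and that $p_1(M)$ takes the value $4$ on a spherical homology class $x$. Then every $\GG_2$ structure on $M$ is homotopic to a closed one, whose cohomology class can be any class that is not a multiple of the dual of $x$. In particular, if $M$ is $2$-connected, $b_3(M)\geq2$ and $p_1(M)/4$ is primitive, then every non-zero cohomology class contains closed $\GG_2$ structures in every homotopy class and of arbitrarily large volume. This applies to many manifolds with holonomy $\GG_2$. We also prove a version for arbitrary fundamental groups.
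\end{abstract}

\maketitle

\section{Introduction}

This article is about the question of which compact $7$-manifolds, and which cohomology classes on them, carry closed $\GG_2$ structures. Both Joyce's perturbation theory and Bryant's Laplacian flow seek a metric with holonomy $\GG_2$ by deforming a closed $\GG_2$ structure within its cohomology class. So this question comes first in either approach.

The analogous question for K\"ahler or symplectic forms leads to strong restrictions on the manifold and on the class. We show that for closed $\GG_2$ structures, under a condition on the first Pontrjagin class, there are essentially no restrictions.

\medskip

A $\GG_2$ structure on an oriented $7$-manifold $M$ is a positive $3$-form $\varphi$, and one exists exactly when $M$ is spin. It is \emph{closed} if $d\varphi=0$, and \emph{torsion-free} if it is also coclosed for the metric it defines. Two $\GG_2$ structures are \emph{homotopic} if they are joined by a path of positive $3$-forms. Our compact manifolds are connected, and have no boundary unless we say so.

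The Laplacian flow $\pt_t\varphi=\Delta_\varphi\varphi$ of closed $\GG_2$ structures \cite{Bryant,BX} preserves the cohomology class and does not decrease the volume. Near a stationary point its behaviour is described by the following theorem of Lotay and Wei \cite{LW} (see also \cite{LL}).

\begin{thm}\label{thm-LW}
Let $\bar\varphi$ be a torsion-free $\GG_2$ structure on a compact $7$-manifold $M$. The Laplacian flow starting at any closed $\GG_2$ structure in $[\bar\varphi]$ sufficiently close to $\bar\varphi$ exists for all time and converges to a point of $\Diff^0(M)\cdot\bar\varphi$.
\end{thm}

A global theory needs to know what initial data there are, and here little is understood; see \cite{FF} for a recent account. On open manifolds, closed $\GG_2$ structures obey Gromov's h-principle \cite{Gromov,EM}. On compact manifolds, h-principles are known for coclosed $\GG_2$ structures \cite{CN} and for several other types of closed stable forms \cite{Donaldson,Mayther}. Their proofs do not apply to closed $\GG_2$ structures, which Crowley and Nordstr\"om \cite{CN} compare in this respect to symplectic structures. The compact examples in the literature come from the constructions of holonomy $\GG_2$ metrics \cite{Joyce96,Kovalev,CHNP}, or from special geometries such as quotients of Lie groups and their resolutions \cite{Fernandez,FFKM}.

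On a compact spin $7$-manifold $p_1$ is divisible by $4$ (see \cite{CN}). Our main result applies when this smallest positive value is attained on a $4$-sphere.

\begin{thm}\label{thm-main}
Let $M$ be a compact simply connected spin $7$-manifold, and let $x\in H_4(M;\Z)$ be a spherical class with $\langle p_1(M),x\rangle=4$. Let $a\in H^3(M;\R)$ be any class which is not a real multiple of the Poincar\'e dual of $x$. Then every $\GG_2$ structure on $M$ is homotopic to closed $\GG_2$ structures in the class $a$, and these can be taken to have arbitrarily large volume.
\end{thm}

\begin{corr}\label{cor-2conn}
Let $M$ be a compact $2$-connected $7$-manifold such that $b_3(M)\geq 2$ and $p_1(M)/4$ is primitive modulo torsion. Then every non-zero class in $H^3(M;\R)$ contains closed $\GG_2$ structures in every homotopy class and of arbitrarily large volume.
\end{corr}

We deduce Theorem \ref{thm-main} from a statement that allows any fundamental group. Let $\Sigma$ be the unit sphere bundle of $\Lambda^2_+S^4\oplus\R$, which is an $S^3$-bundle over $S^4$.

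\begin{thm}\label{thm-general}
Let $M_0$ be a compact spin $7$-manifold and let $M=M_0\#\Sigma$. Suppose that $a\in H^3(M;\R)$ does not vanish on the image of $\pi_3(M_0)$ in $H_3(M_0)\subset H_3(M)$. Then every $\GG_2$ structure on $M$ is homotopic to closed $\GG_2$ structures in the class $a$ of arbitrarily large volume.
\end{thm}

For example, $M_1\#\Sigma\#\Sigma$ has closed $\GG_2$ structures for every compact spin $7$-manifold $M_1$.

Many twisted connected sums satisfy the hypotheses of Corollary \ref{cor-2conn} (see \cite[Table 3]{CHNP}). On such a manifold $(M,\bar\varphi)$, a torsion-free $\GG_2$ structure in a class $a$ forces $\langle p_1\cup a,[M]\rangle<0$ \cite[\S10.2]{Joyce00}. So there is a whole half-space of classes in which the Laplacian flow can be started but cannot converge. In the class $[\bar\varphi]$ itself there are initial data homotopic to $\bar\varphi$ with larger volume, and for these the conclusion of Theorem \ref{thm-LW} fails.

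Our method needs a non-zero cohomology class, so it says nothing about $S^7$. We do not know whether the condition on $p_1$ can be removed.

\medskip

The idea of the proof is to regard $d\chi$, for a $\GG_2$ structure $\chi$, as a distribution of magnetic charge. By a homotopy of $\chi$ we concentrate all of this charge on a \emph{single} very long $3$-sphere $A$, with very small flux through its linking sphere. We shrink $A$ to a round sphere inside a thin tube, and replace the tube by an explicit closed $\GG_2$ manifold which absorbs the flux. Only one surgery is performed, and its framed isotopy class can be fixed in advance. This is what allows us to prescribe the resulting manifold and cohomology class.

The use of one local model to obtain global flexibility is familiar from overtwisted contact structures \cite{BEM}. Theorem \ref{thm-general} resembles the construction of Lagrangian embeddings of $L\#(S^1\times S^2)$ in \cite{EEMS}. The pieces of our model are first-order versions of the Bryant--Salamon structures \cite{BS}. The idea of turning flux through a linking sphere into the volume of an associative sphere is suggested by the $\GG_2$ flop of \cite{AW}.

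\medskip

The article is organised as follows. In \S\ref{sec-prelim} we collect linear algebra and the results we quote. We construct the model in \S\ref{sec-fill} and show in \S\ref{sec-shrink} how to insert it along a long sphere. In \S\ref{sec-reduce} we arrange that $d\chi$ is dual to finitely many families of spheres on which $\chi$ vanishes, and in \S\ref{sec-long} we replace these families by one sphere. The main results are proved in \S\ref{sec-proof}.

\section{Preliminaries}\label{sec-prelim}

Given $1$-forms $\theta_1,\theta_2,\theta_3$ we write $\theta_i^*=\theta_j\wedge\theta_k$ for cyclic $(ijk)$, and $\theta_{123}=\theta_1\wedge\theta_2\wedge\theta_3$. On a $7$-dimensional vector space with coframe $(\theta_1,\theta_2,\theta_3,ds,dt_1,dt_2,dt_3)$ let
\begin{equation}\label{eq-phi}
\phi=ds\wedge\sum dt_i\wedge\theta_i+\sum dt_i\wedge\theta_i^*-dt_{123}.
\end{equation}
A $3$-form is \emph{positive} if it is linearly equivalent to $\phi$. This is an open condition. A positive form determines a metric, a cross product and an orientation, and on an oriented manifold we always require the orientation to be the given one. The space of positive forms with a given orientation is homotopy equivalent to $\R P^7$. We need three standard facts.

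\smallskip
\noindent(P1) A $3$-form $\rho$ on $\R^6$ is \emph{definite} if $\rho=\re dz_{123}$ in some complex coordinates. Together with an orientation it determines the complex structure $J$. The form $du\wedge\omega+\rho$ on $\R\oplus\R^6$ is positive if and only if $\rho$ is definite and $\omega$ \emph{tames} $J$, that is, $\omega^{1,1}>0$ \cite[\S2.1]{Donaldson}. For fixed $\rho$ this is a convex condition on $\omega$.

\smallskip
\noindent(P2) Let $\omega_i$ be $2$-forms on $\R^4$. The form $\sum dt_i\wedge\omega_i+b\,dt_{123}$ on $\R^3\oplus\R^4$ is positive if and only if the matrix $(\omega_i\wedge\omega_j)$ is definite and $b$ is non-zero with the correct sign. This sign is a locally constant function of the triple. Indeed, the contractions of a positive form with non-zero vectors have rank $6$, and any definite triple can be made standard by linear changes of coordinates.

\smallskip
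\noindent(P3) A $3$-plane on which $\phi$ vanishes is called \emph{isotropic}, and a $4$-plane on which it vanishes is \emph{coassociative}. Given orthonormal vectors $e_1,e_2,e_3$, put
\begin{equation}\label{eq-nu}
\nu_0=(e_1\times e_2)\times e_3,\qquad \nu_i=e_j\times e_k .
\end{equation}
The vector $\nu_0$ depends only on the oriented span of the $e_i$, and changes sign with its orientation. The group $\GG_2$ is transitive on orthonormal triples with isotropic span. So for such a triple $\phi$ has the form \eqref{eq-phi} in the coframe dual to $(e_1,e_2,e_3,\nu_0,\dots,\nu_3)$, and we call this frame \emph{adapted}. If the span is almost isotropic then the frame is almost adapted.

\smallskip
Write points of $\R^4$ as $x=(s,t)\in\R\times\R^3$. Let $\sigma$ be the $\SO(4)$-invariant closed $3$-form on $\R^4\setminus0$ with integral $1$ over the unit sphere, where $\R^4$ is oriented by $ds\wedge dt_{123}$. For a coframe $\theta$ on $S^3$ define an exact $3$-form on $S^3\times\R^4$ by
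\begin{equation}\label{eq-tube}
\varphi_\theta=d\sum t_i(\theta_i^*-ds\wedge\theta_i)-dt_{123}.
\end{equation}
It equals \eqref{eq-phi} along $t=0$. We reserve $\vartheta$ for the left-invariant coframe on $S^3=\SU(2)$ with $d\vartheta_i=\vartheta_i^*$. Lemma \ref{lem-inv} below shows that $\varphi_\vartheta$ is positive for $|t|<2$.

The next lemma is a local form of \cite[Proposition 2]{Donaldson}.

\begin{lem}\label{lem-glue}
Let $\varphi_\pm$ be closed $\GG_2$ structures near $\{0\}\times N$ in $\R_u\times N$, with the same orientation and the same pull-back to $\{0\}\times N$. Suppose that they agree outside $\R\times K$ with $K$ compact. Then for each small $\delta>0$ there is a closed $\GG_2$ structure equal to $\varphi_-$ for $u\leq0$, to $\varphi_+$ for $u\geq\delta$, and to both outside $\R\times K$.
\end{lem}
\begin{proof}
Integrating in $u$ gives $\varphi_+-\varphi_-=d\beta$ with $\beta=O(u)$ and $\beta=0$ outside $\R\times K$. Let $\zeta(u)$ increase from $0$ to $1$ on a small subinterval of $(0,\delta)$ close to $0$, with $|u\zeta'|$ small. Then $\varphi_-+d(\zeta\beta)=(1-\zeta)\varphi_-+\zeta\varphi_++O(u\zeta')$ is positive by (P1).
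\end{proof}

We use two h-principles of Gromov \cite{Gromov}; see \cite[\S\S7.2, 10.2, 18.2]{EM}.

\begin{thm}\label{thm-gromov}
{\rm(a)} Let $V$ be a non-compact $7$-manifold and $U\subset V$ a compact domain with connected complement. A $\GG_2$ structure on $V$ which is exact near $U$ is homotopic, relative to a neighbourhood of $U$, to an exact one.

{\rm(b)} Consider an open first-order relation for maps from a cube $B$ to $\R^q$. Suppose that, whenever all entries of the $1$-jet but one partial derivative are fixed, each component of the set of admissible values of that derivative has convex hull $\R^q$. Then a formal solution which is holonomic near $\pt B$ is homotopic, relative to a neighbourhood of $\pt B$, to a genuine solution.
\end{thm}

We also use Cerf's theorem \cite{Cerf} that orientation-preserving diffeomorphisms of $S^3$ are isotopic to the identity, and the following classical unknotting theorem (see \cite{Budney}).

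\begin{thm}\label{thm-unknot}
Two proper embeddings $D^3\to D^7$ which agree near the boundary are isotopic relative to the boundary.
\end{thm}

Throughout, $C$ denotes positive constants independent of the small parameter under discussion.

\section{Filling a round tube}\label{sec-fill}

In this section we show that the singular form $\varphi_\vartheta+c\sigma$ can be made into a smooth closed $\GG_2$ structure by a change of topology. Let $X=S^4$. Let $W$ be the manifold with boundary obtained by plumbing two copies $S_1\times D^4$, $S_2\times D^4$ of $S^3\times D^4$ to the disc bundle of $\Lambda^2_+X$, one at each pole. Thus $W\simeq S_1\vee X\vee S_2$. For $\delta\in(0,1]$ let
\[
Z_\delta=\{|s|\leq7,\ |t|\leq\delta\}\subset\R^4 .
\]

\begin{prop}\label{prop-fill}
There are orientations of $W,S_1,S_2$ and an identification of a collar of $\pt W$ with a collar of the boundary of $S^3\times Z_\delta$, such that the following hold.
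\begin{itemize}
\item[(i)] In $H_3(W)$ we have $[S^3\times\mathrm{pt}]=0$ and $[\mathrm{pt}\times\pt Z_\delta]=[S_1]-[S_2]$.
\item[(ii)] Let $a\in H^3(W;\R)$ satisfy $a(S_2)>0$ and $a(S_1)-a(S_2)=1$. For all sufficiently small $c>0$ there is a closed $\GG_2$ structure $\varphi_c$ on $W$, in the class $ca$, which equals $\varphi_\vartheta+c\sigma$ near $\pt W$. It depends continuously on $(a,\delta,c)$.
\end{itemize}
\end{prop}

The construction is invariant under $G=\SU(2)\times\SU(2)$, which acts on $S^3\times\R\times\R^3$ by $(g_1yg_2^{-1},s,\mathrm{Ad}_{g_2}t)$. The principal orbit is $Y=S^3\times S^2$, with $n=t/|t|\in S^2$. Let $V$ be the area form of $S^2$ and put
\begin{gather*}
\alpha=\sum n_i\vartheta_i,\qquad \kappa=d\alpha+2V,\\
\omega_1=\sum dn_i\wedge\vartheta_i+2V,\qquad \omega_2=\sum\varepsilon_{ijk}\,n_i\,dn_j\wedge\vartheta_k .
\end{gather*}
The isotropy circle acts on $\ker\alpha$ as two copies of its standard representation. Hence $\alpha$ spans the invariant $1$-forms, and $d\alpha,\omega_1,\omega_2,\kappa$ span the invariant $2$-forms. Calculating at $n=(0,0,1)$ shows that the wedge products of distinct members of this list vanish, and that
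\begin{equation}\label{eq-struct}
(d\alpha)^2=\omega_1^2=\omega_2^2=-\kappa^2\neq0,\quad d\omega_1=-\alpha\wedge\omega_2,\quad d\omega_2=\alpha\wedge\omega_1,\quad d\kappa=0.
\end{equation}
The Reeb field of $\alpha$ lies in the kernel of all four $2$-forms. Its flow rotates $(\omega_1,\omega_2)$ at unit speed, and at time $2\pi$ it is the antipodal map of $S^3$. This flow and the map $n\mapsto-n$ generate the equivariant diffeomorphisms of $Y$.

Let $D$ be a simply connected surface. For functions $h>0$ and $k$ and a $1$-form $\lambda$ on $D$, consider the closed form on $D\times Y$ given by
\begin{equation}\label{eq-inv}
\begin{split}
\varphi&=d(-h\omega_1+k\kappa-\lambda\wedge\alpha)\\
&=-dh\wedge\omega_1+h\alpha\wedge\omega_2+\lambda\wedge d\alpha+dk\wedge\kappa-d\lambda\wedge\alpha .
\end{split}
\end{equation}
Since $\sum n_i\vartheta_i^*=\kappa-\omega_1$ and $dt_{123}=d(|t|^3V/3)$, the form $\varphi_\vartheta$ corresponds to
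\begin{equation}\label{eq-std}
h=|t|,\qquad k=k_0(h):=h-h^3/6,\qquad \lambda=h\,d\tilde s,\quad\text{where }\tilde s=s+h^2/4 .
\end{equation}

\begin{lem}\label{lem-inv}
{\rm(a)} The form \eqref{eq-inv} is positive if and only if $dh\wedge\lambda\neq0$, $d\lambda$ is a positive multiple of $dh\wedge\lambda$, and $|dk|<1$ in the metric $dh^2+\lambda^2$.

{\rm(b)} Every invariant exact $\GG_2$ structure on $D\times Y$ takes the form \eqref{eq-inv} after applying the Reeb flow for a time depending on the point of $D$.
\end{lem}
\begin{proof}
(a) Apply (P2) with $\R^4=\ker\alpha\subset TY$. By \eqref{eq-struct}, the quadratic form defined by the wedge product is a multiple of $h^2\alpha^2+dh^2+\lambda^2-dk^2$. It is definite exactly when $dh\wedge\lambda\neq0$ and $|dk|<1$. Such triples $(dh,\lambda,dk)$ form a connected set modulo $\GL(2,\R)$, so the required sign of $d\lambda$ can be read off from \eqref{eq-std} for small $h$.

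(b) Modulo closed forms, an invariant primitive is $h_1\omega_1+h_2\omega_2+k\kappa-\lambda\wedge\alpha$. A positive form does not vanish on a $5$-plane, so $(h_1,h_2)$ is nowhere zero. We rotate it to $(-h,0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-fill}]
\emph{Step 1: a chain of five pieces.} Let $P_1$ and $P_2$ be obtained by capping off $S^3\times(-\infty,0]$ and $S^3\times[0,\infty)$ with $4$-balls. Give them $G$-invariant metrics equal to $ds^2+\sum\vartheta_i^2$ on the ends, and orient them so that the forms $\vartheta_i^*-ds\wedge\vartheta_i$ are self-dual. For $P=P_1,X,P_2$ choose an invariant metric connection on $\Lambda^2_+P$, for which these forms are parallel on the ends. Add to the tautological $2$-form on $\Lambda^2_+P$ the vertical $2$-form $-|t|^3V/3$, extended using the connection, and take the exterior derivative. This gives an invariant closed $3$-form which equals \eqref{eq-phi} along $P$ and equals $\varphi_\vartheta$ over the ends.

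The fibres of $\Lambda^2_+$ over the centres of $P_1$ and $P_2$ are the adjoint representations of the two different factors of $G$, which we call $G_1$ and $G_2$ respectively. The same holds at the two poles of $X$. On $S_i\times\HH$, with $S_i=\SU(2)$, let $G_i$ act by conjugation on $S_i$ and left multiplication on $\HH$, and let the other factor act by right multiplication on $\HH$. Let $b_j$ be the components of the $1$-form $\im(w\,d\bar w)$ on $\HH$. By (P2), one of the invariant closed forms $\vartheta_{123}\pm d\sum\vartheta_j\wedge b_j$ is positive along $S_i$. We orient $S_i$ by this form, and scale the form to have period $a(S_i)$.

Near each fixed point of $G$, in equivariant coordinates linear on the fibres, our form differs from a constant one by $d\beta$, with $\beta$ invariant and vanishing to second order. Cutting off $\beta$ makes the form constant near the point and keeps it positive. The tangent representation is $\R^3\oplus\HH$. Its invariant $3$-forms make up a $2$-dimensional space, and by (P2) any two positive ones are related by scalings of the two summands. We can therefore plumb the five pieces at the fixed points, in the order
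\[
P_1,\ S_1,\ X,\ S_2,\ P_2 .
\]
We obtain an invariant closed $\GG_2$ structure on a neighbourhood of this chain.

\emph{Step 2: a level curve.} The orbit space of the neighbourhood is a strip, whose boundary line is the image of the chain. All other orbits are copies of $Y$. The generator $S^3\times\mathrm{pt}$ of $H_3(Y)$ is an orbit of one factor of $G$, and it contracts to a fixed point. So Lemma \ref{lem-inv}(b) applies on the interior of the strip.

The restriction of the form to a principal orbit is $h\alpha\wedge\omega_2$, and its restriction to each orbit in the chain is zero. Hence $h$ extends continuously by zero to the boundary line. It has no critical points, and equals $|t|$ on the ends. Near the boundary, each sufficiently low level set of $h$ is therefore a single arc joining the two ends; a closed component would enclose a critical point.

Choose the trivialisation in Lemma \ref{lem-inv}(b) to be the standard one on the first end. On the second end it differs from the standard one by a fixed equivariant map of $Y$ preserving $\omega_1$. This map preserves $\alpha$, because $\lambda$ does not vanish on the level arcs. So it is the identity or the antipodal map of $S^3$, and in the latter case we absorb it into the coordinates on that end.

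Now multiply the form by $c$. After rescaling $t$, it is given on the ends by \eqref{eq-tube} with $\theta=\vartheta$ and with $c^{-2}dt_{123}$ in place of $dt_{123}$. Replace this term by $d(m(s)|t|^3V/3)$, where $m>0$ equals $c^{-2}$ for $|s|\leq\frac12$ and $1$ for $|s|\geq1$. The form remains positive near the chain, and it is $\varphi_\vartheta$ for $|s|\geq1$. On the ends $h=|t|$ and $\lambda=h\,ds+d(mh^3/6)$.

Let $\Gamma$ be the level arc $h=h_0$. We claim that the integral of $\lambda$ over the part of $\Gamma$ between $\tilde s=-2$ and $\tilde s=2$ is at most $Cc$, if $h_0\in(0,c)$ is small enough. The contribution of the ends tends to zero with $h_0$. The rest is $c$ times an integral over a low level arc of the unscaled model. That integral is bounded as the level decreases, by Stokes' theorem and the sign of $d\lambda$.

We can thus extend $\tilde s$, from the region $|\tilde s|\geq2$, to a parameter along all of $\Gamma$ such that
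\[
\lambda|_\Gamma=p(\tilde s)\,d\tilde s,\qquad k|_\Gamma=k_0(h_0)+q(\tilde s),\qquad |q'|<p\leq E:=Cc .
\]
Here $p=h_0$ for $|\tilde s|\geq2$, while $q=0$ for $\tilde s\leq-2$ and $q$ is a constant $q_\infty=O(c)$ for $\tilde s\geq2$.

\emph{Step 3: extension to the standard boundary.} We keep the region $h\leq h_0$ and attach $\{(\tilde s,h):h_0\leq h\leq\delta\}\times Y$ along $\Gamma\times Y$. Fix functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\zeta(h)=1$ for $h\leq\delta/2$ and $\zeta(h)=0$ for $h\geq3\delta/4$;
\item $\psi(\tilde s)=0$ for $\tilde s\leq-2$ and $\psi(\tilde s)=1$ for $\tilde s\geq2$;
\item $b(\tilde s)=1$ on $[-2,2]$, $b$ is supported in $(-6,6)$, and $|b'|\leq1/3$.
\end{itemize}
Put $w(h)=E^2/(E+h-h_0)^2$ and $e(h)=\int_{h_0}^hk_0'w$. Since $0<k_0'<1$, we have $0\leq e\leq\min(E,h\sqrt w)$. On the attached region define
\[
\lambda=\big(h+\zeta\,(p-h_0)\big)\,d\tilde s,\qquad k=k_0+\zeta\,(q-b^2e)+(1-\zeta)\,q_\infty\psi .
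\]

We check the conditions of Lemma \ref{lem-inv}(a). For $h\leq\delta/2$ we have $d\lambda=dh\wedge d\tilde s$. If also $|\tilde s|\leq2$, then
\[
|dk|^2=(k_0')^2(1-w)^2+\frac{(q')^2}{(p+h-h_0)^2}<(1-w)+w=1 .
\]
If instead $|\tilde s|\geq2$, then
\[
|dk|^2=(k_0')^2(1-b^2w)^2+\frac{(2bb'e)^2}{h^2}\leq(k_0')^2(1-b^2w)+\tfrac49b^2w<1 .
\]
For $h\geq\delta/2$ the forms $\lambda$, $d\lambda$ and $dk$ differ from those of \eqref{eq-std} by $O(c)$, so the conditions hold for small $c$.

The two structures have the same pull-back to $\Gamma\times Y$ and the same sign of $dh\wedge\lambda$, and they agree for $|\tilde s|\geq6$. Lemma \ref{lem-glue} joins them. The part bounded by $S^3\times\pt Z_\delta$ is a regular neighbourhood of the truncated chain, so it is a copy of $W$. All choices can be made continuously in $(a,\delta,c)$, so the identification of the boundary is independent of these parameters up to isotopy.

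We have already seen that $[S^3\times\mathrm{pt}]=0$. Co-orient the truncated discs $P_j$ by the $3$-form, which is $-dt_{123}$ on their normal spaces. Then $S_i\cdot P_j=\delta_{ij}$, while $\mathrm{pt}\times\pt Z_\delta$ meets $P_1$ once positively and $P_2$ once negatively. This proves (i).

Near $\pt W$ our form is $\varphi_\vartheta+q_\infty\,d\psi\wedge\kappa$. Its periods on $S_1,S_2$ are those of $ca$, so by (i) the second term is cohomologous to $c\sigma$ on a fixed collar. Their difference is $c$ times a fixed exact form. Cutting off a primitive proves (ii).
\end{proof}

\section{Filling a long tube}\label{sec-shrink}

We shall need Proposition \ref{prop-fill} along spheres which are very long and far from round. The next lemma says that the coframe in \eqref{eq-tube} may shrink \emph{arbitrarily fast} as we move towards the core of the tube.

Let $\theta^\tau$ be a family of coframes on $S^3$ such that
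\begin{equation}\label{eq-mono}
\pt_\tau\theta^\tau=S\theta^\tau,\qquad S\text{ a symmetric matrix function},\quad 0\leq S\leq1 .
\end{equation}
Let $\tau$ be a smooth function of $s$ and $|t|^2$, and define a closed form $\varphi$ by substituting $\theta=\theta^{\tau}$ in \eqref{eq-tube}. We take norms in the metric $\sum(\theta^\tau_i)^2+|dx|^2$, and $d\theta^\tau$ denotes the derivative along $S^3$.

\begin{lem}\label{lem-shrink}
For each $N\geq1$ there is $\delta_N>0$ with the following property. At any point where
\[
0\leq|t|\,\pt_{|t|}\tau\leq N\quad\text{and}\quad|t|\,|\pt_s\tau|+|t|\,|d\theta^\tau|\leq\delta_N,
\]
every $3$-form within $\delta_N$ of $\varphi$ is positive.
\end{lem}
\begin{proof}
We have $\pt_\tau\theta^*=S'\theta^*$, where $S'=\operatorname{tr}S-S\geq0$. Let $n=t/|t|$ and $v=|t|\pt_{|t|}\tau$, and define triples of $1$-forms by $\xi=dt+v\,Sn\,d|t|$ and $\xi'=dt+v\,S'n\,d|t|$. Then
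\[
\varphi=ds\wedge\sum\xi_i\wedge\theta_i+\Big(\sum\xi_i'\wedge\theta_i^*-dt_{123}\Big)+O\big(|t||\pt_s\tau|+|t||d\theta^\tau|\big).
\]
We have $\xi'_{123}=b^2dt_{123}$ with $b^2=1+v\langle S'n,n\rangle$. So the bracket equals $b\im\bigwedge_j(\theta_j+\sqrt{-1}\,b^{-1}\xi_j')$, which is definite. The $2$-form $\sum\xi_i\wedge\theta_i$ tames the corresponding complex structure, with the same sign as for $v=0$, provided the quadratic form $\sum\xi_i\xi_i'$ on $\R^3$ is positive. Now $S+S'=\operatorname{tr}S$ and $SS'\geq0$, so
\[
\sum\xi_i\xi_i'=|dt|^2+\big(v\operatorname{tr}S+v^2\langle SS'n,n\rangle\big)(d|t|)^2\geq|dt|^2 .
\]
By (P1) the leading part of $\varphi$ is positive. It ranges over a compact set of forms depending only on $N$, and the lemma follows.
\end{proof}

From now on we use a small parameter $\eps$ and the scales
\begin{equation}\label{eq-scales}
\varrho=\eps^{8/7},\qquad r=\eps^{6/5},\qquad\varrho_0=\eps^{5/4}.
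\end{equation}
They are chosen so that $\eps^{4/3}\ll\varrho_0\ll r\ll\varrho\ll\eps$ and $\varrho^2/\eps\ll r$.

\begin{prop}\label{prop-long}
Fix $C_0\geq1$ and a class $a$ as in Proposition \ref{prop-fill}. Let $\eps$ be sufficiently small and $0<c\leq C_0\eps^4$. Let $\theta$ be a coframe on $S^3$ with $\varrho\vartheta=P\theta$, where $P$ is a symmetric matrix function with eigenvalues $p_1\leq p_2\leq p_3$, and suppose that
\begin{equation}\label{eq-P}
p_1\geq\eps^{C_0},\qquad p_3\leq C_0,\qquad |d\theta|_\theta\leq C_0\,p_2/\varrho .
\end{equation}
Replace a suitable tube $S^3\times\varrho_0Z_\delta$ in $S^3\times\{|x|\leq r\}$ by $W$. Then the resulting manifold has a closed $\GG_2$ structure which equals $\varphi_\theta+c\sigma$ near $|x|=r$ and equals $\varrho_0^3\varphi_{c/\varrho_0^3}$ on $W$.
\end{prop}
\begin{proof}
We first join $\varrho_0\vartheta$ to $\theta$ by a path satisfying \eqref{eq-mono}. Put $\varrho'=\varrho/C_0$ and $P'=P/C_0\leq1$. Follow $e^\tau\varrho_0\vartheta$ until it reaches $\varrho'\vartheta$, and then follow
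\[
\theta(u)=(1-u)\varrho'\vartheta+u\theta=P_u\theta,\qquad P_u=(1-u)P'+u,\quad 0\leq u\leq1 .
\]
The eigenvalues of $P_u$ are at least $\max(u,p_i/C_0)$. Since $\pt_u\theta(u)=(1-P')P_u^{-1}\theta(u)$, condition \eqref{eq-mono} holds in the parameter $2\log(u+\eps^{C_0}/C_0)$. In the metric of $\theta(u)$,
\[
|d\theta(u)|\leq\frac{C}{\varrho'}+\frac{Cu\,|d\theta|_\theta}{u\,p_2}\leq\frac C\varrho .
\]
After reparametrising at the corner we have a smooth path $\theta^\tau$, $0\leq\tau\leq T$, with
\begin{equation}\label{eq-path}
T\leq C\log(1/\eps),\qquad|d\theta^\tau|\leq C\max(e^{-\tau}/\varrho_0,\,1/\varrho),\qquad |d\theta^T|\leq C/\varrho.
\end{equation}

Fix $N$ so large that $\varrho_0e^{T/N}/r\to0$ as $\eps\to0$. For a small $\delta$, put $R^2=|t|^2+(\delta s/7)^2$. Choose a non-decreasing function $\tau(R)\in[0,T]$ which vanishes for $R\leq2\delta\varrho_0$, satisfies $R\tau'\leq N$, and satisfies $R\leq6\delta\varrho_0e^{\tau/N}$ wherever $\tau<T$. On $|x|\leq r$ we then have
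\[
0\leq|t|\pt_{|t|}\tau\leq N,\qquad|t||\pt_s\tau|\leq N\delta,\qquad|t||d\theta^\tau|\leq C\max(\delta,r/\varrho).
\]
We fix $\delta$, independently of $\eps$, so that Lemma \ref{lem-shrink} applies for small $\eps$.

The resulting form $\varphi$ equals $\varphi_\theta$ near $|x|=r$ and $\varphi_{\varrho_0\vartheta}$ near $S^3\times\varrho_0Z_\delta$. Outside the latter set $c|\sigma|\leq Cc/\varrho_0^3\to0$, so $\varphi+c\sigma$ is positive there. After rescaling $x$ by $\varrho_0$, this form is $\varrho_0^3(\varphi_\vartheta+c\varrho_0^{-3}\sigma)$ near the inner boundary, and Proposition \ref{prop-fill} extends it over $W$.
\end{proof}

Replacing $\tau$ by $(1-u)\tau+uT$ preserves the bounds in this proof. Hence $\varphi$ is homotopic to $\varphi_\theta$ relative to $|x|=r$. We use this in \S\ref{sec-proof}.

\section{Reduction to isotropic spheres}\label{sec-reduce}

In this section and the next, $M'$ is a compact $7$-manifold containing a tube $U_0=S^3\times Z_1$ with core $A_0=S^3\times0$. We are given a $\GG_2$ structure $\chi_0$ on $M'$ which equals $\varphi_\vartheta$ near $U_0$. We fix a closed cube $B\subset M'\setminus U_0$, and a ball $B'$ which contains $B$ in its interior and meets $A_0$ in an unknotted disc.

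\begin{prop}\label{prop-reduce}
The $\GG_2$ structure $\chi_0$ is homotopic to a $\GG_2$ structure $\chi$ with the following properties.
\begin{itemize}
\item[(i)] It equals $\varphi_\vartheta$ on $U_0$ and is exact outside $B$.
\item[(ii)] The form $d\chi$ is supported in the interiors of finitely many disjoint sets $U_j=S^3\times Q_j\subset B$, $j\geq1$, where $Q_j\subset\R^4$ is a closed box. On $U_j$ it is the pull-back of $m_0\Theta_j$, where $\Theta_j$ is a product of four smooth probability densities in one variable and $m_0>0$ is independent of $j$.
\item[(iii)] Each fibre of the projection $\pi_j:U_j\to Q_j$ is isotropic. It bounds a $4$-disc in $B$ which is coassociative up to an error as small as we please.
\item[(iv)] Orient each fibre so that $\nu_0$ is close to the outward normal in its disc. Then $d\chi(\nu_0,\dots,\nu_3)\geq0$, and $\nu_0$ is homotopic through nowhere zero normal fields to a constant vector in $\R^4$.
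\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: definite slices.} Apply Theorem \ref{thm-gromov}(a) to the complement of the centre of $B$. After a homotopy we may assume that $\chi_0=d\beta$ outside a compact subset of the interior of $B$, where $\beta$ is a $2$-form on $M'$.

Write $B=B_6\times[0,1]$ with last coordinate $u$, and consider the open relation that $d\beta$ is definite on each slice $u=\text{const}$. We check the hypothesis of Theorem \ref{thm-gromov}(b) (compare \cite{Mayther}). The relation does not involve $\pt_u\beta$. For a coordinate $y$ on $B_6$, write the form on the slice as $dy\wedge\omega+\gamma$. Varying $\pt_y\beta$ changes $\omega$ arbitrarily and fixes $\gamma$. If some $\omega$ is admissible then $\gamma=\alpha'\wedge\omega'$ for a $1$-form $\alpha'$ on $\R^5$, and $\omega$ is admissible exactly when $\omega$ and $\omega'$ span a definite plane in $\Lambda^2(\ker\alpha')^*\cong\R^{3,3}$. This is the positive set of a quadratic form in $\omega$ of positive index $2$. It is connected and its convex hull is the whole space.

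We obtain an exact form $\varphi$ on $M'$, equal to $\chi_0$ outside a compact set $K_0$ in the interior of $B$, such that on $B$
\[
\varphi=du\wedge\omega_u+\rho_u\quad\text{with $\rho_u$ definite.}
\]
Moreover $\rho_u$ is homotopic to the restriction of $\chi_0$ to the slices, through definite forms and relative to $\pt B$. By the convexity in (P1), any $\GG_2$ structure which equals $\varphi$ outside $B$, and whose restriction to the slices is close to $\rho_u$, is homotopic to $\chi_0$.

\emph{Step 2: restoring positivity.} Let $K_1$ be a compact neighbourhood of $K_0$ in the interior of $B$, and let $\ell$ be small. Consider the cells $p+[0,\ell]^6\times[0,\ell^2]$ which meet $K_1$, where $p\in\ell\Z^6\times\ell^2\Z$. For each, choose affine coordinates $z_1,z_2,z_3$ on $\R^6$, centred at $p$ and complex linear for the complex structure at $p$, with $\rho(p)=\re dz_{123}$. We take these coordinate changes and their inverses to be uniformly bounded. So there is a constant $L$ such that $|z|\leq L\ell$ on the cell.

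An index $j$ will consist of a cell and a cyclic permutation of its coordinates. Given $j$, write $w=(z_1,z_2)$ and $z_3=y_1+\sqrt{-1}\,y_2$. Fix an even function $b$, non-increasing on $[0,\infty)$, equal to $1$ on $[0,L]$ and to $0$ on $[2L,\infty)$. Put
\[
\eta_j=b(|w|/\ell)\,b(y_1/\ell)\,b(y_2/\ell)\,dy_1\wedge dy_2 .
\]
Among indices with the same $u$-interval, each of the sets $\{|w|,|y_1|,|y_2|\leq4L\ell\}$ meets boundedly many others. We can therefore choose subintervals $I_j$ of these $u$-intervals, all of length $\ell^2/C$, such that the sets
\[
\tilde U_j=\{|w|,|y_1|,|y_2|\leq4L\ell,\ u\in I_j\}
\]
are pairwise disjoint.

Let $g_j(u)\geq0$ be a bump function equal to $1$ on the $u$-interval of the cell. Let $\check g_j(u)\geq0$ be a bump function with the same integral, supported in the interior of the middle half $I_j'$ of $I_j$. We take them to be translates of two fixed functions of $u/\ell^2$. Then $h_j=\int_{-\infty}^u(g_j-\check g_j)$ has compact support and size $O(\ell^2)$. For a constant $K$ define
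\[
\chi_1=\varphi+K\sum_j(g_j\,du\wedge\eta_j+h_j\,d\eta_j),\qquad\text{so that}\quad d\chi_1=-K\sum_j\check g_j\,du\wedge d\eta_j .
\]
Boundedly many terms are non-zero at each point, and $h_j\,d\eta_j=O(\ell)$. The $(1,1)$-part of $\sum g_j\eta_j$ is non-negative up to $O(\ell)$, and is uniformly positive on $K_1$. Outside $K_1$ the form $\omega_u$ is uniformly taming. So for a fixed large $K$ and all small $\ell$, the values of $\chi_1$ on $B$ lie in a fixed compact set of positive forms. Property (ii) holds for $\chi_1$, with $\pi_j=(|w|,u,y_1,y_2)$, a suitable orientation of $Q_j$, and
\[
U_j=\{L\ell/2\leq|w|\leq3L\ell,\ |y_1|,|y_2|\leq3L\ell,\ u\in I_j'\}.
\]

\emph{Step 3: making the fibres isotropic.} On the slices of $\tilde U_j$ we have $\chi_1=\re dz_{123}+d\gamma_j$, where $\gamma_j$ is the sum of $K\sum_ih_i\eta_i$ and the radial primitive of $\rho_u-\rho(p)$. The coefficients of $\gamma_j$ are $O(\ell^2)$, together with their derivatives in the variables $(z/\ell,u/\ell^2)$.

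The fibres of $\pi_j$ are round spheres in planes $z_3=\text{const}$, so $\re dz_{123}$ vanishes on them. Let $\alpha_0$ be the standard contact form on such a sphere. The $2$-forms on the sphere are spanned by $d\alpha_0$ and the real and imaginary parts of $dz_1\wedge dz_2$. The last two span the multiples of $\alpha_0$. Hence on the fibres
\[
\gamma_j=d(f'\alpha_0)+\re(f\,dz_1\wedge dz_2),
\]
where $f'$ is the coefficient of $d\alpha_0$ in $\gamma_j$, and $f$ obeys the same bounds as $\gamma_j$. Let $\xi_j$ be $\re(f\,dz_1\wedge dz_2)$ multiplied by a cut-off function of $(z/\ell,u/\ell^2)$, equal to $1$ on $U_j$ and supported in $\tilde U_j\cap\{|w|\geq L\ell/4\}$. Put
\[
\chi=\chi_1-\sum_jd\xi_j .
\]
Then $d\chi=d\chi_1$, and the fibres are isotropic for $\chi$. We have $d\xi_j=du\wedge\pt_u\xi_j+O(\ell)$, where $\pt_u\xi_j$ is bounded and has $(1,1)$-part $O(\ell)$. By (P1), the values of $\chi$ again lie in a fixed compact set of positive forms. Its restriction to the slices is $\rho_u+O(\ell)$, so it is homotopic to $\chi_0$. On the flat discs bounded by the fibres we have $\chi=O(\ell)$. This proves (i)--(iii) for small $\ell$.

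For (iv), note that $d|w|(\nu_0)>0$, so $\nu_0$ is homotopic to the radial direction. On the normal space of the disc, $du\wedge dy_1\wedge dy_2$ has the same sign as $\chi$. Indeed this holds for $du\wedge\omega+\re dz_{123}$ when $\omega$ is the standard K\"ahler form, and so by continuity whenever $\omega$ is taming. Finally $\chi(\nu_1,\nu_2,\nu_3)=-1$, and $d\chi$ is a non-positive multiple of $d|w|\wedge du\wedge dy_1\wedge dy_2$.
\end{proof}

\section{Estimates along a long sphere}\label{sec-long}

We now fix $\chi$ as in Proposition \ref{prop-reduce}, and use its metric on $M'$. We also fix a closed $3$-form $\sigma_0$ on $M'\setminus A_0$, equal to $\sigma$ near $A_0$ and to zero near $B$. Let $1/\eps$ be a large odd integer, put
\[
c=m_0\eps^4,
\]
and recall the scales \eqref{eq-scales}. The aim of this section is the following result.

\begin{prop}\label{prop-sphere}
There are an embedding $F:S^3\times\{|x|\leq2r\}\to M'$, a coframe $\theta$ satisfying \eqref{eq-P} with $C_0$ independent of $\eps$, and a closed $\GG_2$ structure $\tilde\varphi$ on the complement of $F(\{|x|<r\})$, with the following properties.
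\begin{itemize}
\item[(i)] $F^*\tilde\varphi=\varphi_\theta+c\sigma$ near $|x|=r$.
\item[(ii)] $|\tilde\varphi-\chi|$ and $|F^*\chi-\varphi_\theta|$ tend to zero uniformly as $\eps\to0$.
\item[(iii)] An isotopy of $M'$ carries $F$ to the standard inclusion in $U_0$, and carries $[\tilde\varphi]$ to $c[\sigma_0]$.
\end{itemize}
\end{prop}

We first construct the sphere, its tube and an approximation to $\tilde\varphi$. Here $\delta_N$ denotes the current, regarded as a form, dual to a co-oriented submanifold $N$.

\smallskip
\noindent\emph{Discretising the charge.} Write $\Theta_j=\prod_{i=1}^4\psi_i$. Cut the line into $1/\eps$ intervals of $\psi_i$-measure $\eps$, and let $\hat\psi_i$ consist of a point mass $\eps$ at a median of each. These points are at least $\eps/C$ apart, and $\hat\psi_i-\psi_i=\Psi_i'$ with $\Psi_i$ compactly supported and $|\Psi_i|\leq\eps$. The identity
\[
\prod_i\hat\psi_i-\prod_i\psi_i=\sum_i\pt_i\Big(\Psi_i\prod_{l<i}\hat\psi_l\prod_{l>i}\psi_l\Big)
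\]
gives a compactly supported $3$-form $\gamma_j$ on $Q_j$, with measure coefficients, such that $m_0\Theta_j+d\gamma_j$ consists of masses $c$ at the points of a grid. The mass of $\gamma_j$ in any ball of radius $r$ is at most $Ccr$.

Let $A_1,A_2,\dots$ be the fibres over all the grid points, oriented as in Proposition \ref{prop-reduce}(iv) and co-oriented by $(\nu_0,\dots,\nu_3)$. There are $O(\eps^{-4})$ of them, and
\[
T^\circ=\chi+c\sigma_0+\sum_j\pi_j^*\gamma_j\qquad\text{satisfies}\qquad dT^\circ=c\sum_{i\geq0}\delta_{A_i}.
\]

\smallskip
\noindent\emph{Joining the spheres.} Since $1/\eps$ is odd, each grid has an edge path through all its points, from one corner to the opposite corner. Number the spheres along these paths, and lift successive edges alternately to $\{1\}\times Q_j$ and $\{-1\}\times Q_j$. Join $A_0$ to the first grid, and each grid to the next, by arcs in $B'$. We take these arcs to be independent of $\eps$ outside the sets $U_j$, $j\geq1$, and to run straight from a corner of $Q_j$ to the corresponding corner of the grid, continuing the alternation.

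Bend each arc within distance $\eps/C$ of its ends, so that the $i$th arc leaves $A_{i-1}$ in the direction $\nu_0$ and reaches $A_i$ in the direction $-\nu_0$. The arcs have length at most $C$ and bounded geometry at scale $\eps$. They stay at distance at least $\eps/C$ from each other and, except near their ends, from the spheres.

The stabiliser $\SU(3)\subset\GG_2$ of a vector is connected. So along the $i$th arc we can choose adapted frames for which $\nu_0$ is the unit tangent and the $e_l$ span the tangent spaces of the spheres at the two ends. If $l_i$ is the length of the arc, this gives coordinates
\[
(y_0,y,z)\in[-5\varrho,l_i+5\varrho]\times B^3(5\varrho)\times B^3(5\varrho)
\]
in which the two spheres are $\{y_0=0,z=0\}$ and $\{y_0=l_i,z=0\}$, and
\begin{equation}\label{eq-chart}
\chi=\phi+O(\varrho/\eps).
\end{equation}
Here $\phi$ is \eqref{eq-phi} with $(\theta,ds,dt)=(dy,dy_0,dz)$, and the estimate holds with derivatives at scale $\varrho$.

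Let $H_i$ be the solid cylinder $\{0\leq y_0\leq l_i,\ |y|\leq\varrho,\ z=0\}$. We flare its ends by a fixed profile scaled by $\varrho$, so that its side meets the spheres smoothly and tangentially at $|y|=2\varrho$. The choice of directions makes the orientations match, and
\[
A=\sum A_i+\sum\pt H_i
\]
is a smooth oriented $3$-sphere. Its normal injectivity radius is at least $\varrho/C$. We call its parts with $|y|\leq4\varrho$ in these charts the \emph{necks}. It is isotropic up to $O(\varrho/\eps)$ on the necks and exactly isotropic elsewhere.

\smallskip
\noindent\emph{The coframe and the tube.} Use logarithmic polar coordinates on the spheres, and arclength divided by $\varrho$ along the necks. This identifies $A$, minus a hemisphere at each end, with $[0,\Lambda]\times S^2$, where $\Lambda\leq\eps^{-6}$. Let $v$ be the first coordinate. The induced metric is $f(v)^2$ times a metric uniformly equivalent to the product metric, with bounded derivatives. Here $\varrho/C\leq f\leq C$ and $|f'|\leq Cf$. The function $f$ is comparable to $\varrho$ on the necks, and grows exponentially from the necks to the middle of each sphere.

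Identify $A$ with the round $S^3$, preserving orientation, by compressing $[0,\Lambda]$ to a fixed interval. We use a function with derivative in $[1/\Lambda,1]$ and bounded second derivative. In local orthonormal coframes $e^*$ of $A$ with $|\nabla e^*|\leq C/f$, we then have $f\vartheta=Le^*$ with $|L|\leq C$ and $|dL|\leq C/f$. Two singular values of $L$ are at least $1/C$ and the third is at least $1/(C\Lambda)$.

Let $\theta$ be the orthonormal coframe given by the polar decomposition $\varrho\vartheta=P\theta$. The derivative of the orthogonal polar factor of $L$ is bounded by $C|dL|$ divided by the sum of the two smallest singular values. Hence $|\nabla\theta|\leq C/f$. Since $p_3\leq C$, $p_2\geq\varrho/(Cf)$ and $p_1\geq\eps^8$, the bounds \eqref{eq-P} hold.

Apply \eqref{eq-nu} to the frame dual to $\theta$, and for $p\in A$ put
\[
F(p,s,t)=\exp_p\Big(s\nu_0+\sum t_i\nu_i\Big).
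\]
The frame is adapted up to $O(\varrho/\eps)$ and has derivative $O(1/\varrho)$. So $F$ is an embedding for $|x|\leq2r$, and there
\begin{equation}\label{eq-Fchi}
|F^*\chi-\varphi_\theta|\leq C(\varrho/\eps+r/\varrho).
\end{equation}

\smallskip
\noindent\emph{Smoothing.} Let $T=T^\circ+c\sum\delta_{H_i}$, with the $H_i$ co-oriented so that $dT=c\,\delta_A$. The mass of $T-\chi$ in any ball of radius $r$ is at most $Ccr^4$. Fix vector fields $V_1,\dots,V_m$ spanning $TM'$, and let $\Phi_b$ be the time-one flow of $\sum b_iV_i$. Let $\tilde\chi$ be the average of $\Phi_b^*T$ against an even mollifier in $b\in\R^m$ of width $r/C$, so that points move by less than $r/4$. Then $\tilde\chi$ is smooth, it is closed at distance more than $r/4$ from $A$, and
\begin{equation}\label{eq-smooth}
|\tilde\chi-\chi|\leq C(r^2+c/r^3)\leq C\varrho/\eps .
\end{equation}
The term $r^2$ comes from averaging $\chi$, and the other from averaging $T-\chi$.

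\smallskip
To join $\tilde\chi$ to $\varphi_\theta+c\sigma$ we need their difference to have a primitive of size $o(r)$, although $A$ is very long. The next two lemmas supply this. Let $A^+=F(S^3\times\{(r,0)\})$.

\begin{lem}\label{lem-flux}
We have $\int_{A^+}\tilde\chi=0$. If $A^+$ is cut along a cross-section of the cylindrical part of a neck, then the integral of $\tilde\chi$ over either part is $O(\varrho^4/\eps)$.
\end{lem}
\begin{proof}
In each neck, rotate the push-off direction from $\nu_0$ to $\pt_{z_1}$, so that for $|y|\leq3\varrho$ the push-off is translation by $r\pt_{z_1}$. This homotopy stays in the region where $\tilde\chi$ is closed. It turns $A^+$ into a cycle $\sum A_i^\dagger+\sum\pt H_i^\dagger$. Here $H_i^\dagger$ is a translate of $H_i$, and $A_i^\dagger$ is a push-off of $A_i$ along a normal field homotopic to $\nu_0$.

The form $\tilde\chi$ is closed near $H_i^\dagger$. Near $A_i^\dagger$ it is the smoothing of $T^\circ$, which is closed on a punctured tubular neighbourhood of $A_i$. In that neighbourhood $A_i^\dagger$ is homotopic to a parallel fibre, by Proposition \ref{prop-reduce}(iv) if $i\geq1$ and trivially if $i=0$. There $T^\circ$ is the sum of $\chi$ and a form pulled back from $\R^4$, and both vanish on fibres. So $\int_{A_i^\dagger}\tilde\chi=0$ for every $i$, which gives the first claim.

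For the second claim, close up one part of $A^+$ by the track of its boundary under the homotopy and a cross-section of $H_i^\dagger$. The same argument shows that the resulting cycle has integral zero. The added chain has volume $O(\varrho^3)$, so by \eqref{eq-chart} and \eqref{eq-smooth} we can replace $\tilde\chi$ by $\phi$ on it, with error $O(\varrho^4/\eps)$. The integral of $\phi$ depends only on the boundary $2$-sphere. After rescaling by $\varrho$, that sphere is within $O(\varrho/\eps)$ in $C^1$ of a sphere in the plane $z=0$, on which $\phi$ vanishes. So this integral is also $O(\varrho^4/\eps)$.
\end{proof}

\begin{lem}\label{lem-primitive}
The restriction $\upsilon$ of $\tilde\chi$ to $A^+\cong A$ has a primitive of size $O(\varrho^2/\eps)$.
\end{lem}
\begin{proof}
On the necks $|\upsilon|\leq C\varrho/\eps$, by \eqref{eq-chart} and \eqref{eq-smooth}. Elsewhere $A$ coincides with some $A_i$, and the forms $\chi$, $\nu_0\lrcorner\chi$ and $\nu_0\lrcorner d\chi$ all restrict to zero on it. The field $\nu_0$ does not depend on $\theta$, and the fibres lie in a compact family. So Cartan's formula gives $\chi|_{A^+}=O(r^2)$.

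In this region $T-\chi$ is pulled back from $\R^4$. The projection to $\R^4$ has derivative $O(r)$ along each $\Phi_b(A^+)$, so the smoothing of $T-\chi$ contributes $O(r^3\cdot c/r^3)$ to $\upsilon$. Hence $|\upsilon|\leq Cr^2$ away from the necks. With $\eta=\varrho^2/\eps$, we conclude that $|\upsilon|\leq C\eta/f$ on all of $A$.

Subtracting the derivative of a form of size $O(r^2)$, supported near the two end hemispheres, we may assume that $\upsilon$ is supported in the interior of $[0,\Lambda]\times S^2$. Write $\upsilon=dv\wedge w_v$, so that $|w_v|\leq C\eta f^2$ in the product metric. Let $I(v)$ be the integral of $\upsilon$ over $[0,v]\times S^2$. By Lemma \ref{lem-flux}, $I(\Lambda)=0$ and $|I|\leq C\eta\varrho^2$ on the cylindrical parts of the necks. Integrating from the nearest neck and using the exponential growth of $f$ gives $|I|\leq C\eta f^2$ everywhere.

Let $V_1$ be the area form of $S^2$ with total area $1$. The Green operator of $S^2$ gives $w_v=I'(v)V_1+d\beta_v$ with $|\beta_v|\leq C\eta f^2$. Then $IV_1-dv\wedge\beta_v$ is a compactly supported primitive of $\upsilon$. Its norm in the metric of $A$ is at most $C\eta$.
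\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sphere}]
On $S^3\times\{r\leq|x|\leq2r\}$ consider the closed form
\[
\Delta=F^*\tilde\chi-\varphi_\theta-c\sigma .
\]
It has size $o(1)$ by \eqref{eq-Fchi} and \eqref{eq-smooth}. It has integral zero over the linking spheres, and restricts to $\upsilon$ on $A^+$.

On the shell $\{r\leq|x|\leq2r\}$, radial integration and the Green operator of the sphere give an operator $\mathcal K$, of norm at most $Cr$ for the supremum norm, with $d\mathcal K+\mathcal Kd=1-\Pi$. Here $\Pi$ sends a function to its mean over $|x|=r$, sends a $3$-form to $\sigma$ times its integral over $|x|=r$, and vanishes in other degrees. Applying $\mathcal K$ in the second factor gives $\Delta=d\mathcal K\Delta+\bar\Delta$, with $|\mathcal K\Delta|=o(r)$ and $\bar\Delta$ pulled back from $S^3$. Restricting to $A^+$ and using Lemma \ref{lem-primitive}, we see that $\bar\Delta$ has a primitive of size $o(r)$.

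So $\Delta=d\beta$ with $|\beta|=o(r)$. Let $\zeta(|x|)$ equal $1$ near $r$ and $0$ near $2r$, with $|\zeta'|\leq C/r$. Then $\tilde\varphi=\tilde\chi-d(\zeta\beta)$ satisfies (i) and (ii), and in particular is positive.

It remains to prove (iii). By Theorem \ref{thm-unknot}, an isotopy supported in $B'$ carries $A$ to $A_0$. Outside $B'$ the form $T-c\sigma_0$ is exact, and $M'\setminus A_0$ deformation retracts to its part outside the interior of $B'$. So the isotopy carries $[\tilde\varphi]=[T]$ to $c[\sigma_0]$.

We must compare framings. For any almost isotropic oriented $3$-manifold $N$, formula \eqref{eq-nu} identifies $\R\oplus TN$ with the normal bundle. By Cerf's theorem, and since $\theta$ is homotopic to $\vartheta$, it suffices to show that the isotopy matches these identifications for $A$ and $A_0$ up to homotopy. They differ by an element of $\pi_3(\SO(4))$, and the natural map
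\[
\pi_3(\SO(4))\to\pi_3(S^3)\oplus\pi_3(\SO(7))
\]
is injective. The first component is, up to sign, the integral of $\sigma_0$ over the image of $A^+$, which vanishes by Lemma \ref{lem-flux}.

For the second component, take a collar $\{s\leq0,\ t=0\}$ of $A_0$, the cylinders $H_i$, and the discs bounded by the $A_i$, $i\geq1$. After a small smoothing they form an immersed, almost coassociative $4$-manifold, which is the boundary connected sum of the collar with a ball. Retracting this ball gives a regular homotopy from $A$ to $A_0$ through almost isotropic immersions, supported in $B'$. It carries one identification to the other. Since $B'$ is contractible, the two frames of $TM'$ along $A_0$ are homotopic, so the second component vanishes too. Uniqueness of tubular neighbourhoods now gives (iii).
\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-general}}\label{sec-proof}

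\begin{proof}[Proof of Theorem \ref{thm-general}]
We first embed $W$ in $M$. The summand $\Sigma$ contains a section $X$ with normal bundle $\Lambda^2_+X$, and a fibre $S_0$ meeting it once. Identify a neighbourhood of $X$ with the disc bundle in $W$, preserving orientation; this can be arranged by composing with $-1$ on the fibres. Let $S$ be a $3$-sphere in $M_0$ with $a(S)\neq0$.

By general position, for any integers $n_1,n_2$ the oriented normal discs over the two poles of $X$ extend to disjoint embedded spheres $S_1,S_2$, in classes $\pm[S_0]+n_i[S]$, which do not meet $X$ again. Choose the $n_i$ so that $a(S_1)>a(S_2)>0$. The normal bundles of these spheres are trivial, so we obtain an orientation-preserving embedding $W\subset M$. After scaling $a$ we may assume $a(S_1)-a(S_2)=1$.

Let $M'$ be obtained from $M$ by replacing $W$ with $U_0=S^3\times Z_1$. Then $M'\setminus A_0$ is homotopy equivalent to $M\setminus W$. By Proposition \ref{prop-fill}(i), the restriction of $a$ is represented by a form $\sigma_0$ as in \S\ref{sec-long}.

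Let $\varphi_0$ be the given $\GG_2$ structure on $M$. Cutting off the term $c\sigma$ in $\varphi_c$ gives a $\GG_2$ structure $\varphi_W$ on $W$ equal to $\varphi_\vartheta$ near $\pt W$. Its homotopy class relative to the boundary does not depend on $c$ or $\delta$. Since $W$ is simply connected and homotopy equivalent to a $4$-complex, the groups $H^k(W;\pi_k(\R P^7))$ vanish. So after a homotopy $\varphi_0=\varphi_W$ on $W$. Replacing $\varphi_W$ by $\varphi_\vartheta$ gives a $\GG_2$ structure $\chi_0$ on $M'$.

Now apply Propositions \ref{prop-reduce} and \ref{prop-sphere}, and fill in the tube by Proposition \ref{prop-long}. For each small $\eps$ we obtain a closed $\GG_2$ structure $\varphi^\eps$ on a compact manifold, which Proposition \ref{prop-sphere}(iii) identifies with $M$. Its class restricts to $ca$ on both $W$ and $M\setminus W$. As $H^2(\pt W)=0$, we have $[\varphi^\eps]=ca$.

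To find the homotopy class, remove $W$ again, cut off $c\sigma$, and put back the inner tube with the form $\varphi_{\varrho_0\vartheta}$. By Proposition \ref{prop-sphere}(ii) and the remark at the end of \S\ref{sec-shrink}, the resulting $\GG_2$ structure on $M'$ is homotopic to $\chi_0$. After an isotopy and a rescaling, the two agree on the tube.

The homotopy restricts to a loop of $\GG_2$ structures on the tube. The fundamental group of this space is $\pi_1\mathrm{Map}(S^3,\R P^7)=\Z/2$, generated by a path from a unit spinor to its negative. Such a path exists on all of $M'$ \cite[\S2.2]{CN}. So we may take the homotopy to be fixed on the tube, and it follows that $\varphi^\eps$ is homotopic to $\varphi_0$.

Finally $c^{-1}\varphi^\eps$ lies in the class $a$. By Proposition \ref{prop-sphere}(ii) its volume is at least $c^{-7/3}/C$, which tends to infinity as $\eps\to0$.
\end{proof}

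To deduce Theorem \ref{thm-main} we need a topological lemma.

\begin{lem}\label{lem-split}
Let $M$ and $x$ be as in Theorem \ref{thm-main}. Then $M\cong M_0\#\Sigma$, in such a way that $x$ is the class of a section of $\Sigma$.
\end{lem}
\begin{proof}
The homomorphism $p_1/4:H_4(M;\Z)\to\Z$ takes the value $1$ on $x$. By Poincar\'e duality, some class in $H_3(M;\Z)$ has intersection number $1$ with $x$. As $M$ is simply connected, the Hurewicz map onto $H_3$ is surjective, so this class is represented by an embedded sphere $S_0$. Let $M_0$ be the result of a surgery on $S_0$, and let $S'\subset M_0$ be the dual $3$-sphere.

The relative Hurewicz theorem gives $\pi_4(M,M\setminus S_0)\cong\Z$. So $x$ is represented by a map of $S^4$ meeting a tubular neighbourhood of $S_0$ in one normal disc. The rest of this map gives a null-homotopy $D$ of $S'$ in $M_0$, which we regard as a homotopy from a small unknot to $S'$.

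Generically this homotopy is an isotopy except for finitely many self-crossings. At a crossing, join the two preimages by an arc in $S^3$. Its image is a loop, and since $M_0$ is simply connected this loop bounds an embedded $2$-disc otherwise disjoint from the sphere. A neighbourhood of the disc is a $7$-ball whose preimage in $S^3$ is a $3$-disc. By Theorem \ref{thm-unknot} we can replace the crossing by an isotopy in that ball, which does not change the homology class of $D$. Isotopy extension then shows that $S'$ bounds an embedded $4$-disc homologous to $D$.

Reversing the surgery in a neighbourhood of this disc gives $M=M_0\#E$, where $E$ is a linear $S^3$-bundle over $S^4$ with fibre $S_0$. Since $[S_0]$ has infinite order, the Euler number is zero. So $E$ is the sphere bundle of $E_0\oplus\R$ for a rank $3$ bundle $E_0$. Its section and $x$ both map to $[D]$ under the injection $H_4(M)\to H_4(M,S_0)\cong H_4(M_0,S')$, so they are homologous. Hence $p_1(E_0)=4$, which means that $E_0\cong\Lambda^2_+S^4$.
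\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Write $M=M_0\#\Sigma$ as in Lemma \ref{lem-split}. Then $H_3(M_0)$ consists of the classes with zero intersection number with $x$, and all of them are spherical. Since $a$ is not a multiple of the dual of $x$, it does not vanish on $H_3(M_0)$, and Theorem \ref{thm-general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-2conn}]
Since $M$ is $2$-connected, every class in $H_4(M;\Z)$ is spherical. The classes $x$ with $\langle p_1,x\rangle=4$ form an affine lattice of rank $b_3-1\geq1$, in a hyperplane which misses the origin. So two of them are linearly independent. A non-zero class $a$ cannot be a multiple of the duals of both, and Theorem \ref{thm-main} applies.
\end{proof}

\end{document}
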